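\documentclass{amsart}
\usepackage{amssymb, amsmath, a4wide}
\usepackage{hyperref}

\title{Analytic compactifications of $\mathbb{C}^3$ - rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\spec{Spec}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\dlog{dlog}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\scrK}{\mathcal{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

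\begin{document}

\begin{abstract}
We prove that every Moishezon compactification of $\cc^3$ is rationally connected, with no restriction on its Betti numbers, singularities or boundary. The same holds for projective compactifications of $\cc^4$ whose open part is affine. We also extend the theorem of Gurjar, Pradeep and Shastri to dimension three: a smooth affine threefold with the rational homology of a point is rationally connected unless it is of log general type. Such a threefold need not be rational. It can be birational to the Fermat cubic, or have a non-zero unramified Brauer group.\\

Nous montrons que toute compactification de Moishezon de $\cc^3$ est rationnellement connexe, de m\^eme que toute compactification projective de $\cc^4$ dont la partie ouverte est affine. Nous montrons aussi qu'une vari\'et\'e affine lisse $\qq$-acyclique de dimension trois qui n'est pas de type log-g\'en\'eral est rationnellement connexe, et qu'elle n'est pas toujours rationnelle.
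\end{abstract}

\maketitle

\section{Introduction}

A \emph{compactification} of $\cc^n$ is a compact normal analytic space which contains $\cc^n$ as the complement of an analytic subset. The problem of describing them goes back to Hirzebruch \cite{hirzebruch}. For $n=2$ the theory rests on one fact, due to Kodaira \cite{kodaira} and Morrow \cite{morrow}: every compactification is rational. This is what allows Mondal \cite{mondal} to treat the curves at infinity as valuations on $\cc(x,y)$, and to read the geometry of the surface off these valuations.

For $n \geq 3$ much less is known, even about projective compactifications. The difficulty is that the algebraic structure induced on $\cc^n$ is not assumed to be the standard one. Kodaira \cite{kodaira} showed that the plurigenera vanish. Rationality is known in situations where there is a classification: for smooth projective threefolds with $b_2=1$ \cite{peternell-schneider, furushima}, for certain threefolds with $b_2=2$ \cite{muller-stach, kishimoto}, and when the boundary is a K\"ahler submanifold of a smooth compactification \cite{li-zhou}.

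In this article we work with the divisorial valuations which are \emph{not} at infinity. Their restrictions to a subfield of the function field are the prime divisors of an open variety, which we call the \emph{shadow} of the subfield. We use shadows in two ways:
\begin{itemize}
\item They receive holomorphic maps from $\cc^n$, which bounds their logarithmic Kodaira dimension (Section \ref{sec-cn}).
\item They inherit vanishing of cohomology, which leads to $\qq$-homology planes (Section \ref{sec-homology}).
\end{itemize}

Our first main result extends the theorem of Kodaira and Morrow. We call a Moishezon space uniruled, or rationally connected, if its smooth projective models are.

\begin{thm} \label{main-thm}
Let $X$ be a Moishezon compactification of $\cc^n$, $n \geq 1$.
\begin{enumerate}
\item \label{main-uniruled} $X$ is uniruled.
\item \label{main-3} If $n = 3$, then $X$ is rationally connected.
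\item \label{main-4} If $n = 4$, $X$ is projective, and the complement of the boundary is an affine variety, then $X$ is rationally connected.
\end{enumerate}
\end{thm}

\begin{rem}
\mbox{}
\begin{enumerate}
\item[(a)] The theorem covers all K\"ahler compactifications. Indeed, their resolutions carry no holomorphic $2$-forms, and are therefore projective.
\item[(b)] A rationally connected surface is rational, so assertion \eqref{main-3} is a three-dimensional form of the theorem of Kodaira and Morrow. It is not the strongest conceivable form: we do \emph{not} prove that $X$ is rational. Corollary \ref{main-cor} below goes part of the way.
\end{enumerate}
\end{rem}

In dimension two, rationality is in fact a consequence of topology alone. Van de Ven \cite{van-de-ven} asked whether compactifications of homology cells are rational. For algebraic surfaces this was proved by Gurjar and Shastri \cite{gurjar-shastri}. It was extended by Gurjar, Pradeep and Shastri \cite{gps} to \emph{$\qq$-acyclic} surfaces, i.e.\ those with the rational homology of a point. The next case is the following (see \cite[Question 8]{asok-ostvaer} and \cite[Section 1]{liu-roy} for the contractible version).

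\begin{question} \label{vdv-question}
Let $Y$ be a smooth affine threefold which is contractible, or only $\qq$-acyclic. Is $Y$ rational? Is it at least rationally connected?
\end{question}

Kaliman and Saveliev \cite{kaliman-saveliev} proved rationality for contractible threefolds with a non-trivial action of the additive group, and Liu and Roy \cite{liu-roy} proved it for the Koras--Russell threefolds. Our second main result needs no group action.

\begin{thm} \label{homology-thm}
A smooth affine $\qq$-acyclic threefold which is not of log general type is rationally connected.
\end{thm}

We leave open the case of log general type. The conclusion of Theorem \ref{homology-thm} cannot be strengthened to rationality, so the theorem of \cite{gps} in its original form stops in dimension two:

\begin{thm} \label{example-thm}
There are smooth affine $\qq$-acyclic threefolds $Y_1$ and $Y_2$, not of log general type, such that
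\begin{enumerate}
\item $Y_1$ is birational to the Fermat cubic threefold, and hence is not rational;
\item $Y_2$ has a non-zero unramified Brauer group, and hence is not stably rational.
\end{enumerate}
\end{thm}

With integer coefficients, on the other hand, the classical cohomological obstructions to stable rationality vanish. We also obtain an affirmative answer to the generalized Serre question for threefolds which are not of log general type.

\begin{cor} \label{main-cor}
Let $X$ be a smooth projective threefold, $D \subset X$ a simple normal crossing divisor, and $Y = X \setminus D$. Assume that either $Y$ is biholomorphic to $\cc^3$, or $Y$ is affine, contractible and not of log general type. Then
\begin{enumerate}
\item \label{cor-diagonal} $X$ has an integral cohomological decomposition of the diagonal. As a complex torus, its intermediate Jacobian is a product of Jacobians of curves.
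\item \label{cor-serre} If $Y$ is affine, then every algebraic vector bundle on $Y$ is trivial.
\end{enumerate}
\end{cor}

\subsection{Organization}
Section \ref{sec-background} collects the known results that we use. Shadows are defined in Section \ref{sec-shadows}. Theorem \ref{main-thm} is proved in Section \ref{sec-cn}, and Theorem \ref{homology-thm} and Corollary \ref{main-cor} in Section \ref{sec-homology}. Section \ref{sec-examples}, which can be read independently, contains the examples of Theorem \ref{example-thm}.

\subsection{Conventions}
Varieties are irreducible and defined over $\cc$. Cohomology has rational coefficients unless we say otherwise. We write $\Pic(V)_\qq = \Pic(V) \otimes \qq$. A smooth variety $V$ is \emph{of log general type} if $K_{\bar V} + D$ is big, where $\bar V$ is a smooth projective compactification with simple normal crossing boundary $D$.

\section{Background} \label{sec-background}

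\subsection{The maximal rationally connected fibration}

\begin{thm}[{\cite[IV.5]{kollar}, \cite{ghs}, \cite{bdpp}}] \label{mrc}
Let $X$ be a smooth projective variety which is not rationally connected. There are a dense open set $X^0 \subseteq X$ and a smooth proper morphism $X^0 \to S^0$ with rationally connected fibers such that $\dim S^0 > 0$, and every rational curve which meets a very general fiber is contained in it. The variety $S^0$ is not uniruled, and the canonical divisor of any smooth projective model of $S^0$ is pseudo-effective.
\end{thm}

We call $\cc(S^0)$ the \emph{MRC field} of $X$. It is algebraically closed in $\cc(X)$. Recall that a surface which is not ruled has a non-zero pluricanonical form.

\subsection{Cohomology of open varieties} \label{sec-cohomology}
Let $V$ be a smooth quasi-projective variety and $(\bar V, D)$ as above. We use the following standard facts (see \cite{deligne} for the Hodge theory).
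\begin{itemize}
\item Removing a closed analytic subset of codimension $\geq 2$ changes neither $\pi_1$ nor $H^2$.
\item If $H^1(V) = 0$, then $\sheaf(V)^* = \cc^*$, the group $\Pic(V)$ is finitely generated, and $\Pic(V)_\qq$ injects into $H^2(V)$. If $H_1(V,\zz) = 0$, then $\Pic(V)$ is torsion free.
\item If $H^1(V) = H^2(V) = 0$, then $\Pic(V)_\qq = 0$, and no smooth projective variety dominated by $V$ has a non-zero holomorphic $1$-form or $2$-form.
\item If $\Pic(V)_\qq = 0$, then $D$ is big, because an ample divisor is $\qq$-linearly equivalent to a divisor supported on $D$.
\end{itemize}

For a function field $F$, let $H^i(F)$ be the direct limit of the groups $H^i(U)$ over the smooth models $U$ of $F$. It vanishes when $i$ exceeds the transcendence degree of $F$. An element $u \in F^*$ has a class $[u] \in H^1(F)$. A prime divisor $Z$ on a model of $F$ gives a residue map $\partial_Z: H^i(F) \to H^{i-1}(\cc(Z))$, which comes from the Gysin sequence. If $u$ is a unit along $Z$ with restriction $\bar u$, then $\partial_Z(\beta \cup [u]) = \partial_Z\beta \cup [\bar u]$. If $\ord_Z$ restricts to $e \ord_C$ on a subfield and $\beta$ comes from that subfield, then $\partial_Z \beta = e\, \partial_C \beta$.

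\subsection{Holomorphic maps from $\cc^n$}
The following lemma belongs to the equidimensional value distribution theory of Kodaira, Carlson--Griffiths and Sakai \cite{kodaira, carlson-griffiths, sakai}. We recall a proof, since we must allow points of indeterminacy.

\begin{lemma} \label{schwarz}
Let $S$ be a smooth projective variety of dimension $d \geq 1$, $B \subset S$ a simple normal crossing divisor, and $E \subset \cc^n$ an analytic subset of codimension $\geq 2$. If a holomorphic map $\phi: \cc^n \setminus E \to S \setminus B$ has rank $d$ at some point, then $K_S + B$ is not big.
\end{lemma}

\begin{proof}
After restricting to a general affine subspace, we may assume $n = d$. Suppose that $K_S+B$ is big. Then so is $K_S + (1-\epsilon)B$ for a small rational $\epsilon > 0$. Hence for some $k$ there are $k$-canonical forms $\sigma_0, \ldots, \sigma_N$, regular on $S \setminus B$ and with poles of order at most $k(1-\epsilon)$ along $B$, whose ratios define an embedding of $S$. Let $s_j$ be sections defining the components of $B$, and choose Hermitian norms. The singular volume form $\Psi = (\sum |\sigma_i|^2)^{1/k}$ satisfies
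\[ dd^c \log \Psi \geq \omega, \qquad \Psi \leq C \prod\nolimits_j \|s_j\|^{2\epsilon - 2}\, \omega^d \]
on $S \setminus B$, for some K\"ahler form $\omega$ on $S$.

Put $\rho = \delta \sum_j \|s_j\|^{2\epsilon}$. For small $\delta > 0$ the form $\omega' = \omega + dd^c \rho$ is the usual K\"ahler metric with cone singularities along $B$, and $\omega'^d \geq c \prod_j \|s_j\|^{2\epsilon-2} \omega^d$ with $c>0$. Write $\phi^*(e^\rho\Psi) = e^u\, dV$, where $dV$ is the Euclidean volume form. Then $u \not\equiv -\infty$, and
\[ dd^c u \geq \phi^* \omega', \qquad (\phi^*\omega')^d \geq c' e^u\, dV. \]
The inequality between the arithmetic and geometric means gives $\Delta u \geq c'' e^{u/d}$ with $c''>0$. The plurisubharmonic function $u$ extends across $E$. The inequality persists on $\cc^d$, because $\Delta u$ is a positive measure and $E$ is a null set. By convexity it also holds for the mollifications of $u$. But it has no smooth entire solutions \cite{osserman}.
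\end{proof}

\subsection{$\qq$-homology planes}

\begin{thm}[{\cite{gurjar-shastri}, \cite{gps}, \cite[Theorem 1.1]{palka}}] \label{gps-thm}
Every normal affine $\qq$-acyclic surface is birationally ruled.
\end{thm}

We use this in the following form. Call a smooth surface $T$ \emph{lean} if the map $H^2(T) \to H^2(\cc(T))$ is zero. A surface which contains a dense lean open set is lean.

\begin{lemma} \label{lean-lemma}
Let $S$ be a smooth projective surface with $q(S) = 0$. If $S$ has a dense lean open set $T$ with $\Pic(T)_\qq = 0$, then $S$ is ruled.
\end{lemma}

\begin{proof}
After blowing up we may assume that $B = S \setminus T$ is a simple normal crossing divisor. Its components span $\Pic(S)_\qq$. Enlarging $T$, we may assume that they form a basis, so that $H^1(T) = 0$. Since $T$ is lean, $H^2(T)$ is spanned by classes of curves, and therefore $H^2(T) = 0$. It follows that the components of $B$ are a basis of $H^2(S)$. The exact sequence $H^2(T) \to H_1(B) \to H^3(S)$ shows that $H_1(B) = 0$.

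By the Hodge index theorem all connected components of $B$ but one, say $k$ of them, are negative definite. Remove the remaining component from $S$ and contract these $k$. The result is a normal affine surface $\hat T$ \cite[Section 2.2]{palka}. We have
\[ \chi(\hat T) = \chi(S) - \chi(B) + k = (2 + b_2(S)) - (k+1+b_2(S)) + k = 1. \]
Moreover $H^1(\hat T) \subseteq H^1(T) = 0$ by normality, and $H^3(\hat T) = H^4(\hat T) = 0$ because $\hat T$ is affine. So $\hat T$ is $\qq$-acyclic, and Theorem \ref{gps-thm} applies.
\end{proof}

\subsection{Affine lines}
The next result is needed only for assertion \eqref{main-4} of Theorem \ref{main-thm}.

\begin{thm}[McLean, Zhou] \label{lines-thm}
Let $Y$ be a smooth affine variety which is biholomorphic to $\cc^n$. Then every point of $Y$ lies in the image of a non-constant morphism $\cc \to Y$.
\end{thm}

Indeed, the completed Liouville manifold of a Stein manifold depends only on the complex structure \cite[Chapter 11]{cieliebak-eliashberg}. So the Liouville domain associated with $Y$ has vanishing symplectic cohomology. Such a domain is $(1,\Lambda)$-uniruled for some $\Lambda$ \cite[Theorem 5.4]{zhou}. For the domain associated with an affine variety, this property implies the stated conclusion \cite{mclean}.

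\section{Shadows} \label{sec-shadows}

\begin{notation}
In this section $Y$ is a smooth quasi-projective variety with function field $\scrK$, and $K \supsetneq \cc$ is a subfield which is algebraically closed in $\scrK$. A prime divisor $Z$ of $Y$ is \emph{horizontal} if $\ord_Z$ is trivial on $K$, and \emph{vertical} otherwise. In the second case $\ord_Z|_K = e_Z \ord_C$, where $e_Z \geq 1$ and $\ord_C$ is a divisorial valuation of $K$, and we say that $Z$ \emph{lies over} $C$.
\end{notation}

\begin{lemma} \label{shadow-lemma}
There are a smooth projective model $S$ of $K$ and a simple normal crossing divisor $B \subset S$ such that the vertical divisors of $Y$ lie over exactly the prime divisors of $S^* = S \setminus B$.
\end{lemma}

\begin{proof}
Start with any smooth projective model. The rational map from $Y$ to it restricts to a smooth surjective morphism between dense open sets. Hence all but finitely many vertical divisors lie over prime divisors of the model, and all but finitely many prime divisors of the model occur. Blow up until all the valuations which occur are prime divisors. Let $B$ be the union of the prime divisors which do not occur. Finally take a log resolution of $B$, and add its exceptional divisors to $B$.
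\end{proof}

\begin{defn}
We call $S^*$ a \emph{shadow} of $Y$ on $K$. We denote by $Y^*$ the largest open subset of $Y$ on which the natural rational map is a morphism $f: Y^* \to S^*$. By construction $Y \setminus Y^*$ has codimension $\geq 2$, and $f^*$ is injective on divisors. The \emph{unit rank} $r(K)$ is the rank of the group
\[ \{u \in \scrK^* : \ord_Z u = 0 \text{ for all horizontal } Z\}/K^*. \]
This is the group of units of the generic fiber of $f$ modulo constants. We call its elements \emph{relative units}.

Assume that $\scrK/K$ has transcendence degree one. The closed points of the corresponding smooth projective curve over $K$ which are not horizontal divisors of $Y$ are the \emph{punctures}. Let $m(K)$ be their number, counted with degrees. Taking divisors of units shows that $r(K) \leq \max(m(K)-1,0)$.
\end{defn}

\begin{prop} \label{shadow-prop}
Assume $H^1(Y) = H^2(Y) = 0$. For a prime divisor $C$ of $S^*$, let $n_C \geq 1$ be the number of vertical divisors which lie over $C$.
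\begin{enumerate}
\item \label{shadow-h1} $H^1(S^*) = 0$. If $H_1(Y,\zz) = 0$, then $H_1(S^*,\zz) = 0$.
\item \label{shadow-pic} $\dim \Pic(S^*)_\qq + \sum_C (n_C - 1) \leq r(K)$.
\item \label{shadow-h2} The map $H^2(S^*) \to H^2(K)$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
The general fiber of $f$ is connected, so $\pi_1(Y) = \pi_1(Y^*)$ maps onto $\pi_1(S^*)$. This gives \eqref{shadow-h1}.

Let $N$ be the space of vertical $\qq$-divisors modulo the span of the divisors of elements of $K^*$. Since $\Pic(Y)_\qq = 0$, every vertical divisor has a multiple which is the divisor of a relative unit. Hence $\dim N \leq r(K)$. On the other hand $f^*$ embeds $\Pic(S^*)_\qq$ in $N$, with cokernel of dimension $\sum (n_C - 1)$. This gives \eqref{shadow-pic}.

Finally, choose a locally closed subvariety of $Y^*$ which is finite and \'etale over a dense open set $T \subseteq S^*$. A class in $H^2(S^*)$ vanishes on this subvariety, because $H^2(Y^*) = 0$. By transfer it vanishes on $T$.
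\end{proof}

The last lemma of this section is a special case of Kawamata's addition theorem for fibrations by curves \cite{kawamata}, made explicit.

\begin{lemma} \label{puncture-lemma}
Assume that $\dim Y = 3$, that $\Pic(Y)_\qq = 0$, and that $K$ is the function field of a surface which is not ruled. If $\scrK/K$ has genus zero and $m = m(K) \geq 3$, then $Y$ is of log general type.
\end{lemma}

\begin{proof}
Let $(X,D)$ be a smooth projective compactification of $Y$ with simple normal crossing boundary. Choose a finite Galois extension $K'/K$ such that $\scrK' = \scrK K' = K'(y)$ and the punctures become $y = a_1, \ldots, a_m \in K'$. Put $w_{ij} = (y-a_i)/(y-a_j)$ and $M = m(m-1)$. Let $\sigma = h\,(d\xi_1 \wedge d\xi_2)^{\otimes k}$ be a non-zero holomorphic pluricanonical form on $S$, and set
\[ \Theta = \prod_{i \neq j} h\,(d\xi_1 \wedge d\xi_2 \wedge \dlog w_{ij})^{\otimes k}. \]
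This $kM$-canonical form does not depend on the expression for $\sigma$. It does not change when $w_{ij}$ is multiplied by an element of $K'^*$. So it is Galois invariant, and it descends to $\scrK$. It has a pole of order $2k(m-1)$ at each puncture, and no other horizontal poles.

Let $Z$ be a prime divisor of $X$ with $\ord_Z|_K = e \ord_C$, $e \geq 1$. After blowing up $S$ we may assume that $C$ is a curve on $S$. Then $\sigma = h_1 (\dlog c \wedge \dlog \xi)^{\otimes k}$, where $c$ is a local equation of $C$, $\xi$ is a unit along $C$, and $\ord_C h_1 \geq k$. Let $Z'$ be a divisor of $\scrK'$ over $Z$, with ramification index $e'$. A wedge product of logarithmic differentials has at most a simple pole along $Z'$. Therefore
\[ e' \ord_Z \Theta + kM(e'-1) = \ord_{Z'} \Theta \geq kM(ee'-1), \]
so that $\ord_Z \Theta \geq 0$.

It follows that $K_X + \frac{2}{m} D$ is $\qq$-linearly equivalent to an effective divisor. Since $D$ is big and $2/m < 1$, the divisor $K_X + D$ is big.
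\end{proof}

\section{Compactifications of $\cc^3$ and $\cc^4$} \label{sec-cn}

Let $X$ be a Moishezon compactification of $\cc^n$, and $\mu: X' \to X$ a modification with $X'$ smooth and projective. Let $Y$ be the set of points of $\cc^n$ over which $\mu$ is an isomorphism. It is a Zariski open subset of $X'$, and $\cc^n \setminus Y$ is analytic of codimension $\geq 2$. In particular $H_1(Y,\zz) = 0$ and $H^2(Y) = 0$.

For every subfield $K$ as in Section \ref{sec-shadows}, the set $\cc^n \setminus Y^*$ is also analytic of codimension $\geq 2$. So Lemma \ref{schwarz}, applied to $f: Y^* \to S^*$, gives:
\begin{equation} \label{special}
\text{no shadow of $Y$ is of log general type.}
\end{equation}
This includes $Y$ itself, which is a shadow on $K = \scrK$. Statement \eqref{special} is a logarithmic instance of Campana's principle that varieties dominated by $\cc^n$ are special \cite{campana}. We now play it off against Proposition \ref{shadow-prop}.

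\begin{prop} \label{rank-prop}
If $K$ is the function field of a variety which is not uniruled, then $r(K) \geq 1$. If that variety is a surface, then $r(K) \geq 2$.
\end{prop}

\begin{proof}
The divisor $K_S$ is pseudo-effective, and $K_S + B$ is not big by \eqref{special}. It follows that
\begin{equation} \label{not-big}
\text{neither $B$ nor any $K_S + tB$ with $t > 0$ is big.}
\end{equation}
In particular an ample divisor $H$ of $S$ is non-zero in $\Pic(S^*)_\qq$. Proposition \ref{shadow-prop} then gives $r(K) \geq 1$.

Now suppose that $S$ is a surface and $r(K) = 1$. Then $H$ spans $\Pic(S^*)_\qq$, so $K_S \sim_\qq aH + B'$ with $a \in \qq$ and $B'$ supported on $B$. If $a > 0$, then $K_S + tB$ is big for large $t$. If $a < 0$, then $B' \sim_\qq K_S - aH$ is big, and hence so is $B$. By \eqref{not-big} we must have $a = 0$. Since $H_1(S^*,\zz) = 0$, the group $\Pic(S^*)$ is torsion free. Therefore there is a rational $2$-form $\eta$ whose divisor is supported on $B$.

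Let $\sigma$ be a non-zero holomorphic $k$-canonical form on $S$. The function $h = \sigma/\eta^{k}$ is regular on $S^*$. It is not constant, since otherwise $\eta$ would be holomorphic, whereas $p_g(S) = 0$. The polar divisor of $h$ is nef and supported on $B$. By \eqref{not-big} its self-intersection is zero, so $h$ is a morphism $S \to \pp^1$. Since $q(S) = 0$, its Stein factorization is a fibration $g: S \to \pp^1$. We may assume that the fiber $F = g^{-1}(\infty)$ is contained in $B$.

Every component $B_i$ of $B$ lies in a fiber of $g$, since otherwise $tF + B_i$ would be big for large $t$. Hence $K_S \cdot F = \dv(\eta) \cdot F = 0$, and $g$ is an elliptic fibration. Since $\chi(\sheaf_S) = 1$, the canonical class of its relatively minimal model is numerically equivalent to
\[ \Big(-1 + \sum_i \big(1 - \tfrac{1}{m_i}\big)\Big) F, \]
where the $m_i$ are the multiplicities of the multiple fibers. As $S$ is not ruled, there are at least two multiple fibers. We may therefore assume that the fiber over $0$ is $lF_0$ with $l \geq 2$.

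On $S^*$ the divisor of the function $g$ is $lF_0$. Since $\Pic(S^*)$ is torsion free and $\sheaf(S^*)^* = \cc^*$, the function $g$ is an $l$-th power in $K$. This contradicts the connectedness of the fibers of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
We may assume that $X'$ is not rationally connected. Let $K$ be its MRC field and $d$ the transcendence degree of $K$. Then $d \neq 1$, since $X'$ has no holomorphic $1$-forms. Proposition \ref{rank-prop} gives $r(K) \geq 1$, so $K \neq \scrK$ and $d < n$. This proves assertion \eqref{main-uniruled}.\\

\noindent{\bf Proof of assertion \eqref{main-3}:} Here $d = 2$, and $\scrK/K$ has genus zero. By Proposition \ref{rank-prop} we have $r(K) \geq 2$, hence $m(K) \geq 3$. Lemma \ref{puncture-lemma} shows that $Y$ is of log general type. This contradicts \eqref{special}.\\

\noindent{\bf Proof of assertion \eqref{main-4}:} We may take $\mu$ to be an isomorphism over $\cc^4$, so that $Y$ is affine and biholomorphic to $\cc^4$. Let $X^0 \to S^0$ be as in Theorem \ref{mrc} and put $Y^0 = Y \cap X^0$. Choose relative units $u_1, \ldots, u_r$ which are independent modulo $K^*$, where $r = r(K)$. Shrink $S^0$ so that it is affine and the $u_i$ are units on $Y^0$.

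Let $L$ be the algebraic closure of $K(u_1, \ldots, u_r)$ in $\scrK$. Let $V^0$ be the spectrum of the integral closure of $\sheaf(S^0)[u_1^{\pm1}, \ldots, u_r^{\pm 1}]$ in $L$. There is a dominant morphism $p: Y^0 \to V^0$.

By Theorem \ref{lines-thm}, a very general point of $Y$ lies on the image $\ell$ of a non-constant morphism $\cc \to Y$. This curve is contained in a fiber of $Y^0 \to S^0$. The units $u_i$ are constant on it, so $p$ contracts $\ell$. Hence $L$ has transcendence degree at most $3$. Since $L \neq K$ and $d \geq 2$, we conclude that $d = 2$ and that $L$ has transcendence degree $3$. Proposition \ref{rank-prop} gives $r \geq 2$.

A relative unit for $L$ is a unit on the preimage under $p$ of a dense open subset of $V^0$. It is therefore constant on the curves $\ell$ through very general points. So it is algebraic over $L$, and hence lies in $L$. Thus $r(L) = 0$. If $V^*$ is a shadow of $Y$ on $L$, Proposition \ref{shadow-prop} gives $\Pic(V^*)_\qq = 0$.

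We apply Lemma \ref{puncture-lemma} to the threefold $V^*$ and the subfield $K \subset L$. The extension $L/K$ has genus zero, because the fibers of $X^0 \to S^0$ are rationally connected. Over each $K$-horizontal divisor of $V^*$ lies a $K$-horizontal divisor of $Y$. So the $u_i$ are relative units for $V^*$ too, and there are at least $r+1 \geq 3$ punctures. Hence $V^*$ is of log general type, contradicting \eqref{special}.
\end{proof}

\section{Homology three-spaces} \label{sec-homology}

Our plan is to descend acyclicity to a surface and then apply Theorem \ref{gps-thm}. Kaliman and Saveliev \cite{kaliman-saveliev} did this for quotients by the additive group, and $\cc^*$-fibrations of acyclic threefolds are studied in \cite{gkmmr}. In our situation there is no group action to start with, and no morphism from $Y$ to a surface is given.

\begin{proof}[Proof of Theorem \ref{homology-thm}]
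Let $Y$ be as in the theorem, and $(X,D)$ a smooth projective compactification with simple normal crossing boundary. Suppose that $X$ is not rationally connected, and let $K$ be its MRC field. If $K = \scrK$, then $K_X$ is pseudo-effective and $K_X + D$ is big, contrary to the hypothesis. The transcendence degree of $K$ is not $1$, since $q(X) = 0$. So a shadow $S^* \subseteq S$ of $Y$ on $K$ is a surface which is not ruled, and $p_g(S) = q(S) = 0$. By Lemma \ref{lean-lemma},
\begin{equation} \label{no-lean}
\text{there is no dense lean open set $T_0 \subseteq S$ with $\Pic(T_0)_\qq = 0$.}
\end{equation}
We derive a contradiction in four steps.\\

\noindent{\bf Step 1: the generic fiber is $\cc^*$.} Lemma \ref{puncture-lemma} gives $m(K) \leq 2$, so $r(K) \leq 1$. The surface $S^*$ is lean by Proposition \ref{shadow-prop}, and hence $\Pic(S^*)_\qq \neq 0$ by \eqref{no-lean}. The same proposition now shows that
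\begin{itemize}
\item $r(K) = 1$ and $\dim \Pic(S^*)_\qq = 1$;
\item exactly one vertical divisor $Z_C$ lies over each curve $C$ of $S^*$.
\end{itemize}
There are thus two punctures, both defined over $K$. Write $\scrK = K(w)$, with the punctures at $w = 0, \infty$. For every sufficiently small affine open set $T' \subseteq S^*$, the product $T' \times \cc^*$ is an open subset of $Y$. Its complement is a union of vertical divisors.

Let $C$ be a curve of $S^*$, with local equation $c \in K$ at its generic point. Put
\[ Z = Z_C, \qquad e = e_Z, \qquad k = \ord_Z w, \qquad w_C = w^e/c^k. \]
Then $w_C$ is a unit along $Z$. We call $C$ \emph{toric} if the restriction $\bar w_C$ of $w_C$ to $Z$ is transcendental over $\cc(C)$. In that case no cancellation can occur among the terms of least order of a Laurent polynomial in $w$. That is,
\begin{equation} \label{monomial}
\ord_Z \Big( \sum\nolimits_j h_j w^j \Big) = \min\nolimits_j \ord_Z(h_j w^j) \qquad \text{for } h_j \in K.
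\end{equation}
The curves which meet $T'$ are toric, so only finitely many curves are not. Let $T \subseteq S^*$ be the complement of the non-toric curves.\\

\noindent{\bf Step 2: $T$ is lean.} Let $\beta \in H^2(T)$, take $T' \subseteq T$ as above, and put $\gamma = \beta \cup [w] \in H^3(T' \times \cc^*)$. We claim that $\partial_Z \gamma = 0$ for every vertical divisor $Z = Z_C$. Since $\beta \cup [c] \in H^3(K) = 0$, we have $e\gamma = \beta \cup [w_C]$ in $H^3(\scrK)$. Therefore
\[ \partial_Z \gamma = \partial_C \beta \cup [\bar w_C]. \]
If $C$ is toric, then $C$ meets $T$, and so $\partial_C \beta = 0$. If $C$ is not toric, then both factors come from the field $\cc(C)(\bar w_C)$. This field has transcendence degree one, so the product vanishes. The claim follows.

By the Gysin sequence, $\gamma$ extends to $Y \setminus \Sigma$ for some closed set $\Sigma$ of codimension $\geq 2$. Since $H^3(Y) = 0$, the group $H^3(Y \setminus \Sigma)$ embeds in $H^4_\Sigma(Y)$, which is pure of weight $4$. So $\gamma \in W_4 H^3(T' \times \cc^*)$. The K\"unneth formula then gives $\beta|_{T'} \in W_2H^2(T')$, i.e.\ $\beta|_{T'}$ is the restriction of a class on $S$. Since $p_g(S) = 0$, that class is a combination of curves. Hence $\beta$ vanishes in $H^2(K)$.\\

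\noindent{\bf Step 3: a torus action.} If a non-toric curve $C$ were non-zero in $\Pic(S^*)_\qq$, then $S^* \setminus C \supseteq T$ would contradict \eqref{no-lean}. So all non-toric curves are torsion in $\Pic(S^*)$. Consequently
\[ \Pic(T)_\qq = \Pic(S^*)_\qq \neq 0, \]
and there is an element $g$ of the ring
\[ R = \sheaf(S^*) = \sheaf(Y) \cap K \]
whose zero set in $S^*$ is $S^* \setminus T$.

Let $Y_g$ be the affine open subset of $Y$ where $g \neq 0$. Its coordinate ring consists of the elements of $K[w,w^{-1}]$ which have non-negative order along $Z_C$ for all toric $C$. By \eqref{monomial} this ring is graded by the powers of $w$. So $\cc^*$ acts on $Y_g$, with ring of invariants $R[1/g]$. A general orbit is the intersection of $Y$ with a complete fiber of $X^0 \to S^0$, and is therefore closed. It follows that $R$ has fraction field $K$.

By Zariski's finiteness theorem \cite{zariski}, the intersection of a normal affine domain with a subfield of transcendence degree two is finitely generated. Thus $S_0 = \spec R$ is a normal affine surface. There are morphisms
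\[ \pi: Y \to S_0, \qquad \tau: S^* \to S_0, \]
and $\tau$ is birational. The Krull domain $R$ is defined by the valuations of the curves of $S^*$. Hence every curve of $S_0$ is the strict transform of a curve of $S^*$. The open subset $T_1 \subseteq S_0$ where $g \neq 0$ is the quotient of $Y_g$ by $\cc^*$. By Luna's slice theorem it has only cyclic quotient singularities.\\

\noindent{\bf Step 4: conclusion.} There are two cases.\\

\noindent{\bf Case 1: $\tau$ contracts a curve $E$.} Then $E$ is not torsion in $\Pic(S^*)$. For otherwise some element of $R$ would vanish exactly on $E$; it would be a non-unit which vanishes on no curve of $S_0$. So $\Pic(S^* \setminus E)_\qq = 0$.

Let $T_2$ be the complement in $T$ of all the contracted curves. By Zariski's main theorem, $\tau$ identifies $T_2$ with the complement of a finite set in $T_1$. The links of the points of $T_1$ are rational homology spheres, so $H^2(T_1) \to H^2(T_2)$ is onto. This map factors through $H^2(T)$, and $T$ is lean. Hence $T_2$ is lean, and so is $S^* \setminus E \supseteq T_2$. This contradicts \eqref{no-lean}.\\

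\noindent{\bf Case 2: $\tau$ contracts no curve.} Then $\tau$ is an open immersion with finite complement. No divisor of $Y$ is contracted to a point by $\pi$, so all non-empty fibers of $\pi$ are curves. The image $S_1 = \pi(Y)$ is therefore open. It has finite complement in $S_0$, and it contains $T_1$.

Through every point of $Y$ there is a smooth surface germ which meets the fiber in an isolated point. This germ is finite over $S_1$. So $S_1$ has only quotient singularities \cite{brieskorn}, and in particular it is $\qq$-factorial. Hence there is a line bundle $\mathcal L$ on $S_1$ whose class spans $\Pic(S^*)_\qq$. Replacing $\mathcal L$ by a power, we may assume that $\pi^* \mathcal L$ is trivial. A trivialization lifts $\pi$ to a morphism
\[ \tilde \pi: Y \to \mathcal L^\times, \]
where $\mathcal L^\times$ is the complement of the zero section.

The ratio of this trivialization to a rational section of $\mathcal L$ has vertical divisor. So it equals $hw^j$ with $h \in K^*$, and $j \neq 0$ because $\mathcal L$ is not trivial. Locally over $T_1$, a fiber coordinate of $\mathcal L^\times$ thus pulls back to an invertible homogeneous function of degree $j$. It follows that $Y_g \to \mathcal L^\times|_{T_1}$ is the quotient by the group of $|j|$-th roots of unity. In particular this map is injective on rational cohomology.

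The surface $S_1$ is not compact, so $H^4(S_1) = 0$. By the Gysin sequence of the $\cc^*$-bundle $\mathcal L^\times$, there is a class $\zeta \in H^3(\mathcal L^\times)$ whose integral along the fibers is $c_1(\mathcal L)$. Now $\tilde\pi^*\zeta \in H^3(Y) = 0$. So $\zeta$ vanishes over $T_1$, and hence so does $c_1(\mathcal L)$. This is impossible, because $\mathcal L$ is non-zero in $\Pic(T)_\qq$, and this space injects into $H^2(T)$ since $q(S)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
By Theorems \ref{main-thm} and \ref{homology-thm}, $X$ is rationally connected. Liu and Roy \cite{liu-roy} prove that all algebraic vector bundles are trivial on a contractible smooth affine threefold with a rationally connected compactification. This gives assertion \eqref{cor-serre}.

For assertion \eqref{cor-diagonal}, let $D_i$ be the components of $D$. Since $Y$ is contractible, $H_k(D,\zz) \cong H_k(X,\zz)$ for $k \leq 4$. In particular these Hodge structures are pure. The Mayer--Vietoris spectral sequence of $D$ gives an exact sequence
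\[ 0 \to \bigoplus_i H_3(D_i,\zz) \to H_3(D,\zz) \to \ker\Big( \bigoplus_{i<j} H_2(D_i \cap D_j,\zz) \to \bigoplus_i H_2(D_i,\zz) \Big) \to 0. \]
The last group is torsion free and of the wrong weight, so it is zero. Thus the Gysin map $\bigoplus_i H^1(D_i,\zz) \to H^3(X,\zz)$ is an isomorphism. Consequently $H^3(X,\zz)$ is torsion free and $J(X) \cong \prod_i \Pic^0(D_i)$. The Poincar\'e divisors give a universal codimension two cycle on $J(X) \times X$.

The same spectral sequence shows that $p_g(D_i) = 0$, because $h^{2,0}(X) = 0$. So each $D_i$ is ruled or has irregularity at most one. In either case $\Pic^0(D_i)$ is the Jacobian of a curve. The integral Hodge conjecture holds for one-cycles on products of Jacobians \cite{beckmann-fortman}, so the minimal class of $J(X)$ is algebraic. By \cite[Theorem 4.1]{voisin}, a rationally connected threefold with torsion free $H^3$, a universal codimension two cycle and algebraic minimal class has a cohomological decomposition of the diagonal.
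\end{proof}

\section{Homology three-spaces which are not rational} \label{sec-examples}

The idea is to give a conic bundle a model in which most degenerate fibers are double copies of $\cc^*$. Rational cohomology does not see such fibers. For surfaces, twisted $\cc^*$-rulings of this kind appear in \cite{fujita}. The last step of the construction is Kaliman's modification \cite{kaliman}.

\begin{prop} \label{conic-prop}
Let $b \in \cc[t,z]$ be a non-constant polynomial which is not divisible by $t$. Assume that $b$ and its partial derivatives have no common zero with $t \neq 0$. Then the threefold
\begin{equation} \label{conic}
\xi^2 - t\eta^2 = b(t,z)
\end{equation}
is birational to a smooth affine $\qq$-acyclic threefold which is not of log general type.
\end{prop}

\begin{proof}
Let $W$ be the quotient of
\[ \{ (t,z,x,y,\lambda) \in \cc^5 : x^2 - ty^2 = 1,\ \lambda^2 = b(t,z) \} \]
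by the free involution $\iota$ which changes the signs of $x$, $y$ and $\lambda$. Its function field is generated by $t$, $z$, $\xi = \lambda x$ and $\eta = \lambda y$. So $W$ is birational to \eqref{conic}. The open subset $W^\circ$ where $t \neq 0$ is smooth.

To compute its cohomology, put $t = s^2$ and $u = x + sy$. This presents $W^\circ$ as the quotient of
\[ \cc^*_u \times \{ (s,z,\lambda) : s \neq 0,\ \lambda^2 = b(s^2,z) \} \]
by the commuting involutions
\[ \iota: (u,s,z,\lambda) \mapsto (-u,s,z,-\lambda), \qquad \iota': (u,s,z,\lambda) \mapsto (u^{-1},-s,z,\lambda). \]
The map $u \mapsto -u$ acts trivially on $H^*(\cc^*)$, and the quotient of the second factor by $\lambda \mapsto -\lambda$ is $\cc^* \times \cc$. So the $\iota$-invariant cohomology is the exterior algebra on $[u]$ and $[s]$. The involution $\iota'$ fixes $[s]$ and changes the sign of $[u]$. Hence $H^*(W^\circ)$ has the basis $1, [t]$.

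Choose $z_0$ with $b(0,z_0) \neq 0$. Let $P \in W$ be the image of a point $(0,z_0,1,0,\lambda_0)$, and $\mathfrak m$ its maximal ideal. Then $W$ is smooth at $P$, and $t$ is part of a system of local coordinates there. Put
\[ Y = \spec \sheaf(W)[\mathfrak m/t]. \]
This is the blow-up of $W$ at $P$, with the strict transform of $\{t=0\}$ removed. So $Y$ is smooth and affine. It is the disjoint union of $W^\circ$ and a divisor $E \cong \cc^2$, along which $t$ vanishes to order one. The residue of $[t]$ generates $H^0(E)$, and the Gysin sequence shows that $Y$ is $\qq$-acyclic. Finally, the general fiber of $(t,z): Y \to \cc^2$ is $\cc^*$, so $Y$ is not of log general type.
\end{proof}

Theorem \ref{example-thm} follows from two choices of $b$.

\begin{example}[The Fermat cubic]
Take $b = 1 + t^3 + z^3$. The projective closure of \eqref{conic} is the cubic threefold
\[ t_0(\xi^2 - t_0^2) - t(\eta^2 + t^2) - z^3 = 0. \]
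Each of the two binary cubics in this equation has distinct roots, and so is a sum of two cubes of linear forms. Hence this is the Fermat cubic. It is not rational, by the theorem of Clemens and Griffiths \cite{clemens-griffiths}.
\end{example}

\begin{example}[An Artin--Mumford class]
Take $b = b_1b_2$, where
\[ b_1 = z^2 - t^3 - t, \qquad b_2 = b_1 - 1. \]
The zero set of $b$ consists of two disjoint smooth curves of genus one. Let $\scrK$ be the function field of \eqref{conic}. The quaternion class $(t,b)$ vanishes over $\scrK$, so we may put
\[ \alpha = (t,b_1) = (t,b_2) \in \Br(\scrK). \]

The function $t$ is not a square on either curve. It has simple zeros on the second. On the first its divisor is $2(Q - \infty)$, where $Q = (0,0)$, and $Q - \infty$ is not principal. Hence $(t,b_1)$ and $(t,b_2)$ are both non-zero in $\Br(\cc(t,z))$. The kernel of $\Br(\cc(t,z)) \to \Br(\scrK)$ is $\{0, (t,b)\}$. It follows that $\alpha \neq 0$.

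Let $v$ be a discrete valuation of $\scrK$ which is trivial on $\cc$. If $v(t) \neq 0$, then $t^3 + t = t\theta^2$ for some $\theta$ in the completion. So $b_1 = z^2 - t\theta^2$ is a norm, and $\alpha$ vanishes over the completion. If $v(t) = 0$, it suffices to show that $v(b_1)$ or $v(b_2)$ is even. When $v(z) < 0$, we have $v(b_1) = 2v(z)$. When $v(z) \geq 0$, one of the two valuations is zero, since $b_1 - b_2 = 1$.

Thus $\alpha$ is a non-zero unramified class, and \eqref{conic} is not stably rational \cite{artin-mumford}.
\end{example}

\end{document}
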